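# Homeomorphism Classification of Positively Curved Manifolds with Almost Half-Maximal Symmetry Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected $n$-manifold ($n\ge 8$) of positive sectional curvature and symmetry rank at least $\frac n4+1$ is homeomorphic to a sphere, a complex projective space or a quaternionic projective space. This was known for rank $[\frac{n-1}2]$; at the smaller rank the complex case was known only up to homotopy. We also prove, with no curvature assumption, that a smooth homotopy $\mathbb CP^m$ with an effective action of a torus of rank at least $3\log_2m+12$ is PL homeomorphic to $\mathbb CP^m$. In particular, Petrie's conjecture holds for tori of logarithmic rank.

## 0. Introduction

The symmetry rank of a Riemannian manifold is the rank of its isometry group. A basic goal in positive curvature is to identify the manifolds for which this rank is large (cf. [Gro]). Throughout the paper, manifolds are closed and smooth, and actions are smooth.

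Grove and Searle showed that a positively curved $n$-manifold has symmetry rank at most $[\frac{n+1}2]$, and they classified the case of equality up to diffeomorphism ([GS]). Wilking showed that for $n\ge10$, a simply connected one of symmetry rank at least $\frac n4+1$ is *homeomorphic* to $S^n$ or $\mathbb HP^{n/4}$, or *homotopy equivalent* to $\mathbb CP^{n/2}$ ([Wi]).

Fang and Rong obtained a homeomorphism classification for $n\ge 8$ and rank $[\frac{n-1}2]$, and they asked whether there is a critical rank in Wilking's range above which such a classification holds ([FR]). Dessai and Wilking then proved that the homotopy complex projective spaces in this range have standard Pontryagin classes ([DW]). This leaves finitely many possibilities in each dimension, but it does not determine the homeomorphism type.

Our first result answers the question of Fang and Rong: the homeomorphism classification holds in the whole range.

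**Theorem A.** *For $n\ge8$, a closed simply connected $n$-manifold of positive sectional curvature and symmetry rank at least $\frac n4+1$ is homeomorphic to $S^n$, $\mathbb CP^{n/2}$ or $\mathbb HP^{n/4}$.*

All three spaces occur. The statement is false for $n=7$, because of the Aloff–Wallach spaces ([AW]).

To pass from homotopy type to homeomorphism type we need no curvature, and much less symmetry than in Theorem A.

**Theorem B.** *Let $M$ be homotopy equivalent to $\mathbb CP^m$, $m\ge3$, and let a torus $T^d$ act effectively on $M$. Then $M$ is PL homeomorphic to $\mathbb CP^m$ under either of the following conditions:*

(B.1) $d\ge 3\log_2m+12$.

(B.2) $m<4d-1$ *and* $m^2<2^{d+2}$.

Theorem B of [FR] assumes positive curvature and $d=m-1$. By (B.1), any homotopy classification at rank $3\log_2 m+12$ or more gives the homeomorphism type of the complex projective spaces in it. This applies, for instance, to those in Wilking's cohomological classification for $n\ge6000$ and rank $\frac n6+1$ ([Wi]).

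Petrie conjectured that a homotopy $\mathbb CP^m$ with a non-trivial circle action has the Pontryagin classes of $\mathbb CP^m$ ([Pe1]), and he proved this for effective $T^m$-actions ([Pe2]). The best bound on the rank that we know of is $m<4d-1$ ([DW]). The proof of (B.1) includes the following improvement from a linear to a logarithmic bound.

**Theorem C.** *Let $M$ be homotopy equivalent to $\mathbb CP^m$, and let $T^d$ act effectively on $M$ with $d\ge3\log_2m+12$. Then $p(M)=(1+x^2)^{m+1}$, where $x$ generates $H^2(M;\mathbb Z)$. Moreover, the tangent representations at the fixed points differ from those of a linear action by one virtual representation, the same at all fixed points.*

Dessai and Wilking show that for $m<4d-1$ the tangent representations equal the linear ones, and that their bound is optimal for this conclusion. So the virtual representation in Theorem C cannot be omitted.

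Condition (B.2) also sharpens the homotopy classification of Krishnan and Wiemeler ([KW]).

**Corollary D.** *A closed simply connected $10$-manifold of positive sectional curvature and symmetry rank at least $3$ is homeomorphic to $S^{10}$ or $\mathbb CP^5$.*

We do not determine the smooth structures, and we do not reach tori of bounded rank. We leave these two problems open.

**Problem 0.1.** Can "homeomorphic" be replaced by "diffeomorphic" in Theorem A? (Positively curved exotic spheres in infinitely many dimensions are announced in [Ga].)

**Problem 0.2.** Can the logarithm in (B.1) be replaced by a constant?

We now outline the proof of Theorem B. As in [FR], we use Sullivan's splitting invariants, which are signatures and Kervaire invariants. Instead of constructing a submanifold of codimension two, we compute these invariants from equivariant characteristic classes. There are two ingredients:

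(0.3.1) The equivariant Chern character of the tangent bundle is a sum of few exponentials. A convexity argument then locates the exponents, and this gives the signatures.

(0.3.2) The Kervaire classes are annihilated by every Steenrod operation that annihilates the cohomology of $B\mathbb Z_2^2$ in the same degree. On the other hand, a non-zero equivariant Kervaire class would be divisible by $d+1$ independent linear forms. These two facts are incompatible when $m^2<2^{d+2}$.

Section 1 collects known results and sets up the linear model. Section 2 contains three combinatorial lemmas, and Section 3 proves Theorem C. Section 4 studies the Kervaire classes. Theorem B is proved in Section 5, and Theorem A and Corollary D in Section 6.

## 1. Preliminaries

### a. Splitting invariants

**Theorem 1.1** ([Su], cf. [Wa, §14C]). *For $m\ge3$, a homotopy equivalence $f:M\to\mathbb CP^m$ is homotopic to a PL homeomorphism if, for $2\le i\le m-1$, the transverse restriction $f^{-1}(\mathbb CP^i)\to\mathbb CP^i$ has zero surgery obstruction. This obstruction is one eighth of the difference of signatures for even $i$, and the Kervaire invariant for odd $i$.*

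**Theorem 1.2** ([RS], cf. [MM, Ch. 4]). *There is a class $K=K_2+K_6+K_{10}+\cdots$ in $H^*(G/PL;\mathbb Z_2)$ with the following properties. It is additive under Whitney sum. For an even-dimensional manifold $N$ with total Wu class $v(N)$, a normal invariant $\nu:N\to G/PL$ has Kervaire invariant $\langle v(N)^2\,\nu^*K,[N]\rangle$.*

We also write $K$ for its pullbacks to $G/O$ and $SG$, and $\nu(f)$ for the smooth normal invariant of $f$. The signature of $f^{-1}(\mathbb CP^i)$ is determined by $p(M)$, by the signature theorem. Hence we obtain

**Corollary 1.3.** *Let $f:M\to\mathbb CP^m$ be a homotopy equivalence, $m\ge3$. If $p(M)=(1+x^2)^{m+1}$ and $\nu(f)^*K_j=0$ for all $j\le2m-2$, then $M$ is PL homeomorphic to $\mathbb CP^m$.*

### b. The linear model

Let $T=T^d$ act effectively on a homotopy $\mathbb CP^m$, denoted by $M$. Let $\Sigma\to M$ be the principal circle bundle with Euler class $x$. Then $\Sigma$ is a homotopy $(2m+1)$-sphere. The action lifts ([HY]), so $\hat T=T\times S^1$ acts effectively on $\Sigma$, with $S^1$ acting freely.

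Let $\Lambda$ be the character group of $\hat T$, and put $W=\Lambda\otimes\mathbb Q$. Let $\deg:\Lambda\to\mathbb Z$ be restriction to $S^1$. Its kernel $\Lambda_0$ is the character group of $T$.

Let $F_a$ be the components of $M^T$, let $\Sigma_a\subset\Sigma$ be their preimages, and put $n_a=\chi(F_a)$. The group $\hat T$ acts on the fibres over $F_a$ by a character $w_a$ of degree one. The isotropy group $T_a=\ker w_a$ projects isomorphically onto $T$, and its character group is $\Lambda/\mathbb Zw_a\cong\Lambda_0$. Put
$$V=\bigoplus_a n_a\mathbb C_{w_a},\qquad e_V=\prod_aw_a^{n_a}.$$
Following [Pe1], we compare $M$ with $P(V)$. A group is *$p$-toral* if its identity component is a torus and its component group is a finite $p$-group. The next lemma is standard (cf. [Bre, Ch. VII]).

**Lemma 1.4.**

(1.4.1) *The $w_a$ are distinct, $\sum n_a=m+1$, and $H^*(F_a;\mathbb Z)=\mathbb Z[x]/(x^{n_a})$.*

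(1.4.2) *If $L\subset\hat T$ is $p$-toral, then $\dim\Sigma^L=\dim S(V)^L$.*

(1.4.3) *For every prime $p$, the $w_a$ span $\Lambda/p\Lambda$.*

(1.4.4) $H^*_{\hat T}(\Sigma;\mathbb Q)=\operatorname{Sym}(W)/(e_V)$ *and* $H^*_{\hat T}(\Sigma_a;\mathbb Q)=\operatorname{Sym}(W)/(w_a^{n_a})$.

*Proof.* (1.4.1) By Smith theory, $\Sigma^{T_a}$ is an integral homology sphere. It has a free circle action, so it is connected and equals $\Sigma_a$. Now use the Gysin sequence and $\chi(M^T)=\chi(M)$.

(1.4.2) If $\Sigma^L$ is empty, no $w_a$ is trivial on $L$. Otherwise $\Sigma^L$ is a mod $p$ homology sphere, and $\Sigma^L/S^1$ is a mod $p$ cohomology $\mathbb CP^j$. Its $T$-fixed set consists of the $F_a$ with $w_a|_L$ trivial. Comparing Euler characteristics gives $j+1=\dim_{\mathbb C}V^L$.

(1.4.3) Otherwise some element of order $p$ acts trivially on $V$. By (1.4.2) it acts trivially on $\Sigma$, a contradiction.

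(1.4.4) The second formula follows from (1.4.1) and $\hat T=T_a\times S^1$. The equivariant Euler class of $\Sigma$ is a polynomial of degree $m+1$, and it is non-zero because $S^1$ acts freely. By the second formula it is divisible by each $w_a^{n_a}$. The Gysin sequence gives the first formula. ∎

**Lemma 1.5.** *Let $\eta\ne0$ be a weight of $T_a$ on $T_z\Sigma$, $z\in\Sigma_a$. Then $w_b|_{T_a}=j\eta$ for some $b$ and some integer $j\neq0$.*

*Proof.* Let $L=\ker\eta\subset T_a$, and let $Q$ be the component of $\Sigma^L$ containing $\Sigma_a$. Write $L=L_2\times L'$, with $L_2$ a $2$-toral group and $L'$ of odd order. The mod $2$ homology sphere $\Sigma^{L_2}$ is orientable, and $Q$ is a fixed component of $L'$ in it. So $Q$ and $N=Q/S^1$ are orientable.

Suppose that $F_a$ is the only $T$-fixed component in $N$. The equivariant class $w_a^{n_a-1}$ has degree $\dim F_a<\dim N$, so its integral over $N$ is zero. But by the localization formula, this integral is $\pm1$ divided by the product of the normal weights of $F_a$ in $N$.

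Hence $\Sigma_b\subset Q$ for some $b\ne a$. Then $w_b|_{T_a}$ is non-trivial and is trivial on $\ker\eta$. ∎

Consider the class
$$\delta=(T\Sigma\oplus\mathbb R-V)\otimes_{\mathbb R}\mathbb C\in K_{\hat T}(\Sigma).$$
For a character $\eta$ of $T_a$, let $\delta_a(\eta)$ be its multiplicity in $\delta$ at a point of $\Sigma_a$. Thus $\delta_a$ is the complexified difference of the tangent representations of $M$ and of $P(V)$. It is an even function, supported on at most $4m$ points. We regard it as a function on $\Lambda_0$, or extend it by zero to $W/\mathbb Qw_a$.

The action is *linear* if all $\delta_a=0$. We say that it has *constant defect* if the function $\delta_a$ on $\Lambda_0$ does not depend on $a$.

**Theorem 1.6** ([DW]). *If $m<4d-1$, then the action is linear and $p(M)=(1+x^2)^{m+1}$.*

### c. Positive curvature

**Theorem 1.7.** *Let $M$ be a closed simply connected $n$-manifold of positive sectional curvature and symmetry rank $d$.*

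(1.7.1) ([Wi, Theorem 2]) *If $n\ge10$ and $d\ge\frac n4+1$, then $M$ is homeomorphic to $S^n$ or $\mathbb HP^{n/4}$, or homotopy equivalent to $\mathbb CP^{n/2}$.*

(1.7.2) ([FR, Theorem A]) *If $n=8$ and $d\ge3$, then $M$ is homeomorphic to $S^8$, $\mathbb CP^4$ or $\mathbb HP^2$. If $n=9$ and $d\ge4$, then $M$ is homeomorphic to $S^9$.*

(1.7.3) ([KW]) *If $n=10$ and $d\ge3$, then $M$ is homotopy equivalent to $S^{10}$ or $\mathbb CP^5$.*

## 2. Functions with Small Support

In this section $W$ is any rational vector space of dimension $d+1\ge2$. Functions are rational-valued and finitely supported, and $|\mu|$ is the number of points in the support of $\mu$. The *projection of $\mu$ along $v$* is the function on $W/\mathbb Qv$ obtained by summing over the lines parallel to $v$.

The first lemma is the familiar distance bound for a product of parity-check codes.

**Lemma 2.1.** *If $\mu\ne0$ has zero projection along $r$ independent vectors $v_1,\dots,v_r$, then $|\mu|\ge2^r$.*

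*Proof.* The case $r=0$ is clear. Choose a linear function that vanishes on $v_1,\dots,v_{r-1}$ but not on $v_r$. The support meets at least two of its level sets. Apply induction to the restrictions of $\mu$ to these two sets. ∎

Next we recover a function from its projections, by a procedure like bit-flipping decoding.

**Lemma 2.2.** *Let $v_0,\dots,v_d$ be a basis of $W$, and let $\delta_i$ be a function on $W/\mathbb Qv_i$ for each $i$. Assume that for $i\neq j$, the functions $\delta_i$ and $\delta_j$ have the same projection to $W/(\mathbb Qv_i+\mathbb Qv_j)$. If $\sum|\delta_i|<2^{(d+1)/2}$, then there is a function $\mu$ on $W$, with $|\mu|\le\sum|\delta_i|$, whose projection along $v_i$ is $\delta_i$ for every $i$.*

*Proof.* View a point in the support of $\delta_i$ as a line parallel to $v_i$, weighted by the value of $\delta_i$. Let $Y$ be the set of all these lines. We use induction on its cardinality, and may assume $Y\neq\emptyset$.

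We shrink an affine subspace $E$ that is parallel to the span of $\{v_i\}_{i\in J}$ and contains a line of $Y$. Start with $E=W$. Suppose that for some $i\in J$, the $i$-th coordinate takes two different values on the lines of $Y$ that lie in $E$ and are not parallel to $v_i$. One of these values is taken by at most half of the lines in $E$. Fix the $i$-th coordinate at that value, and delete $i$ from $J$.

The process stops after $t\le\log_2\#Y<\frac{d+1}2$ steps. Then $\#J=d+1-t>t$ and $\#J\ge2$. For each $i\in J$, the lines of $Y$ in $E$ that are not parallel to $v_i$ now share their $i$-th coordinate. In particular, $E$ contains at most one line of $Y$ in each direction.

Let $l\subset E$ be a line of $Y$, parallel to $v_j$ and of weight $c$. For $i\in J-\{j\}$, the hypothesis shows that the plane $l+\mathbb Qv_i$ contains a line of $Y$ parallel to $v_i$ and of weight $c$. So $E$ contains exactly one line for each direction in $J$, all of weight $c$, and they pass through a common point $\xi$.

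Subtract from the $\delta_i$ the projections of the function with value $c$ at $\xi$ and zero elsewhere. This removes $\#J$ lines and creates at most $t$ new ones, so induction applies. ∎

**Lemma 2.3.** *Let the finite set $\{w_a\}$ span $W$, and let $\deg$ be a linear function with $\deg w_a=1$ for all $a$. Put $r=[\frac{d+1}2]$. Then there is a linear function $\phi$, with $0\le\phi(w_a)\le1$ for all $a$, such that each of the sets $\{w_a:\phi(w_a)=0\}$ and $\{w_a:\phi(w_a)=1\}$ has rank at least $r$.*

*Proof.* The linear functions with $0\le\phi(w_a)\le1$ form a compact rational polytope of dimension $d+1$. It has $0$ and $\deg$ as vertices. On an edge path from $0$ to $\deg$, let $\phi$ be the first vertex for which $\{w_a:\phi(w_a)=1\}$ has rank at least $r$.

The constraints that are equalities along the preceding edge have rank $d$. Those with value $1$ have rank at most $r-1$, since they hold at the preceding vertex. Those with value $0$ therefore have rank at least $d-r+1\ge r$. ∎

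## 3. Proof of Theorem C

We return to the notation of Section 1b, and put $B=4m(d+1)$. The only numerical assumption in this section is
$$B<2^{d/2}.\tag{3.0}$$
It follows from $d\ge3\log_2m+12$, which gives $4m\le2^{d/3-2}$ and $d+1<2^{d/6+2}$.

**Lemma 3.1.** *There is an even function $\mu$ on $W$ with $|\mu|\le B$ such that*
$$\operatorname{ch}(\delta)=\sum_\xi\mu(\xi)\exp(\xi)$$
*in the completion of $H^*_{\hat T}(\Sigma;\mathbb Q)$. For every $a$, the projection of $\mu$ along $w_a$ is $\delta_a$.*

*Proof.* By (1.4.4), $\operatorname{ch}(\delta)$ is represented by a power series $f$ in the completion of $\operatorname{Sym}(W)$. Decomposing the bundles over $\Sigma_a$ according to the characters of $T_a$, we get
$$f\equiv\sum_{\eta\in S_a}P_{a,\eta}(w_a)\exp(\eta)\pmod{w_a^{n_a}}.\tag{3.1.1}$$
Here $S_a\subset\Lambda_0$ has at most $4m+1$ elements, and the $P_{a,\eta}$ are polynomials with $P_{a,\eta}(0)=\delta_a(\eta)$.

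Distinct exponentials are linearly independent. Hence a finite sum $\sum q(\eta)\exp(\eta)$ is divisible by a linear form $v\neq 0$ if and only if $q$ has zero projection along $v$.

Choose a basis $w_0,\dots,w_d$ of $W$ among the $w_a$. Reducing $f$ modulo two of them shows that $\delta_0,\dots,\delta_d$ satisfy the hypothesis of Lemma 2.2. Let $\mu$ be the resulting function. The function $\mu(\xi)-\mu(-\xi)$ has zero projection along each $w_i$ and at most $2B<2^d$ points of support. So $\mu$ is even, by Lemma 2.1.

The series $g=f-\sum\mu(\xi)\exp(\xi)$ is divisible by $w_0,\dots,w_d$. Suppose that for some $a$ we have $g=w_a^jg'$, with $j<n_a$ and $w_a\nmid g'$. Write
$$\exp(\xi)=\exp(\xi-\deg(\xi)w_a)\exp(\deg(\xi)w_a).$$
By (3.1.1), $g'$ modulo $w_a$ is then a non-zero combination of at most $B+4m+1<2^d$ exponentials.

This combination is divisible by the image of each $w_i\ne w_a$, and $d$ of these images are independent. That contradicts Lemma 2.1. Thus $g$ is divisible by every $w_a^{n_a}$, and hence by $e_V$. Reducing modulo $w_a$ gives the last assertion. ∎

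**Lemma 3.2.** *The support of $\mu$ lies in $\{\xi\in\Lambda:|\deg\xi|\le2\}$.*

*Proof.* Fix a prime $p$. By (1.4.3), some of the $w_a$, say $w_0,\dots,w_d$, form a basis of $\Lambda\otimes\mathbb Z_{(p)}$. Let $X_i\subset W$ be the set of points whose $i$-th coordinate is not in $\mathbb Z_{(p)}$.

For $j\ne i$, the set $X_i$ is a union of lines parallel to $w_j$. These lines miss $\Lambda$, so $\delta_j$ vanishes on them. Hence $\mu|_{X_i}$ has zero projection along $d$ independent vectors, and it vanishes by Lemma 2.1. As $p$ and $i$ are arbitrary, $\mu$ is supported in $\Lambda$.

Now take $\phi$ as in Lemma 2.3. If $\phi(w_a)=0$, then $\phi$ descends to $W/\mathbb Qw_a$. By Lemma 1.5, every point in the support of $\delta_a$ is the image of some $w_b/j$, with $j$ a non-zero integer. So $|\phi|\le1$ on this support.

The restriction of $\mu$ to $\{|\phi|>1\}$ therefore has zero projection along $r=[\frac{d+1}2]$ independent vectors. Since $B<2^r$, it vanishes. The same argument applies to $\deg-\phi$. On the support of $\mu$ we conclude that $|\deg|\le|\phi|+|\deg-\phi|\le2$. ∎

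Let $U=\mathbb Z_{(2)}^\times$ be the group of rational numbers with odd numerator and odd denominator.

**Lemma 3.3.** *For every non-zero $\xi\in W$, $\ \sum_{u\in U}\mu(u\xi)=0$.*

*Proof.* We first prove the same statement for $\delta_a$ and a non-zero $\eta\in W/\mathbb Qw_a$. We may assume that $\eta$ is a character of $T_a$, since otherwise we can replace it by a character in $U\eta$, or else the sum is empty.

Let $L$ be the maximal $2$-toral subgroup of $\ker\eta$. The characters trivial on $L$ are those in $\mathbb Z_{(2)}\eta$. So the sum of $\delta_a$ over $\mathbb Z_{(2)}\eta$ is $\dim\Sigma^L-\dim S(V)^L$, which is zero by (1.4.2). Subtracting the same identity for $2\eta$ gives $\sum_{u\in U}\delta_a(u\eta)=0$.

Now choose a basis $w_0,\dots,w_d$ among the $w_a$, and an index $i$ for which the coordinate $\xi^i$ is non-zero. On the hyperplane $\{\zeta:\zeta^i=\xi^i\}$ define
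$$\bar\mu(\zeta)=\sum_{u\in U}\mu(u\zeta).$$
Then $|\bar\mu|\le B$. By the first part, $\bar\mu$ has zero projection along each $w_j$ with $j\ne i$. So $\bar\mu=0$ by Lemma 2.1. ∎

*Proof of Theorem C.* Suppose that $\mu(\xi)\ne0$ and $\deg\xi\ne0$. By Lemma 3.2, every point of $U\xi$ in the support has degree $\pm1$ or $\pm2$. So the only such points are $\pm\xi$. Since $\mu$ is even, Lemma 3.3 gives $2\mu(\xi)=0$, a contradiction.

Thus $\mu$ is supported in $\Lambda_0$. By Lemma 3.1, $\delta_a=\mu$ for all $a$, so the action has constant defect. Moreover, $\operatorname{ch}(\delta)$ restricts to a constant in $H^*_{S^1}(\Sigma;\mathbb Q)=H^*(M;\mathbb Q)$. Hence $TM$ has the same rational Pontryagin classes as $m+1$ copies of the line bundle with first Chern class $x$. As $H^*(M;\mathbb Z)$ is torsion free, $p(M)=(1+x^2)^{m+1}$. ∎

## 4. The Kervaire Classes

From now on, cohomology has $\mathbb Z_2$ coefficients. For a finite connected complex $X$, let $\pi^0(X)$ be its stable cohomotopy ring and $I(X)$ the ideal of classes of degree zero. Then $[X,SG]=1+I(X)$, and Whitney sum corresponds to multiplication. For $u,v\in I(X)$, put
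$$\kappa(u)=(1+u)^*K,\qquad b(u,v)=\kappa(u+v)-\kappa(u)-\kappa(v).$$

The next lemma is essentially due to Brumfiel, Madsen and Milgram ([BMM]). We include a derivation from Brown's theory of quadratic forms.

**Lemma 4.1.**

(4.1.1) *$b$ is biadditive, and $b(uv,w)=0$.*

(4.1.2) *$\kappa(uv)=b(u,v)$, $\ \kappa(uvw)=0$, and $\kappa(4u)=0$.*

*Proof.* Let $N$ be a connected manifold of dimension $2k>0$. By Atiyah duality, $\pi^0(N)$ is the bordism group of normal maps $g:N'\to N$, of any degree, covered by a map of stable normal bundles. Fix a Wu orientation of the normal bundle of $N$. We use the following facts from [Bro] (cf. [BMM, §1]).

(i) Each $N'$ has a function $q_{N'}:H^k(N')\to\mathbb Z_4$ with
$$q_{N'}(y+y')=q_{N'}(y)+q_{N'}(y')+2\langle yy',[N']\rangle.$$
The argument of its Gauss sum is an invariant $\sigma(q_{N'})\in\mathbb Z_8$. This defines a homomorphism $\sigma:\pi^0(N)\to\mathbb Z_8$.

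(ii) Let $E=\Sigma^\infty K(\mathbb Z_2,k)$, and let $[y]\in E^0(N)$ be the stabilization of $y\in H^k(N)$. There is a homomorphism $h:E^0(N)\to\mathbb Z_4$ with $q_{N'}(g^*y)=h(\alpha\cdot[y])$, where $\alpha\in\pi^0(N)$ is the class of $g$.

(iii) If $g$ has degree one, then on the orthogonal complement of $g^*H^k(N)$, the function $q_{N'}$ is twice the quadratic form that defines the Kervaire invariant.

For $u\in I(N)$, the functions $q_N(y)=h([y])$ and $h((1+u)[y])$ refine the same non-singular pairing. Hence
$$h(u[y])=2\langle\ell(u)y,[N]\rangle$$
for a unique $\ell(u)\in H^k(N)$, and $\ell$ is additive.

Up to degree $2k$, the only non-zero homotopy groups of $E$ are $\pi_k=\pi_{2k}=\mathbb Z_2$. This gives an exact sequence $H^{2k}(N)\to E^0(N)\to H^k(N)$ of $\pi^0(N)$-modules. Since $I(N)$ annihilates both ends, $I(N)^2$ annihilates $E^0(N)$. Thus $\ell(uv)=0$.

Let $s(u)$ be the Kervaire invariant of $1+u$. Completing the square in the Gauss sum shows that the function $q_N+2\langle\ell\,\cdot\,,[N]\rangle$ has invariant $\sigma(q_N)-2q_N(\ell)$. By (i) and (iii),
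$$4s(u)=\sigma(1+u)-\big(\sigma(1)-2q_N(\ell(u))\big)=\sigma(u)+2q_N(\ell(u)).$$
Together with Theorem 1.2, this gives
$$\langle v(N)^2\,b(u,v),[N]\rangle=s(u+v)-s(u)-s(v)=\langle\ell(u)\ell(v),[N]\rangle .$$
The right side is biadditive, and it vanishes when $u$ is a product.

Each identity in (4.1.1) asserts that some class $c\in H^{\mathrm{even}}(X)$ of positive degree is zero. We have shown that $\langle v(N)^2g^*c,[N]\rangle=0$ for every $g:N\to X$ with $\dim N$ even. If $c\ne0$, Thom's theorem provides such a $g$ that detects the lowest non-zero component of $c$, a contradiction. This proves (4.1.1).

Additivity of $K$ under Whitney sum gives $\kappa(u+v+uv)=\kappa(u)+\kappa(v)$. Expanding the left side by (4.1.1) gives $\kappa(uv)=b(u,v)$. Hence $\kappa(uvw)=b(uv,w)=0$. Finally, $\kappa(4u)=2\kappa(2u)+b(2u,2u)=0$. ∎

**Lemma 4.2.** *If a Steenrod operation $\theta$ vanishes on $H^j(B\mathbb Z_2^2)$, then $\theta K_j=0$ in $H^*(G/O)$.*

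*Proof.* The algebra $H^*(SO)$ is generated by the suspensions of the Stiefel–Whitney classes, and these extend over $SG$. By the Leray–Hirsch theorem for $SO\to SG\to G/O$, the map $H^*(G/O)\to H^*(SG)$ is injective.

By the Barratt–Priddy theorem ([BP]), $SG$ has the homology of the infinite symmetric group. By Quillen's theorem ([Qu], cf. [MM, Ch. 3]), the cohomology of a symmetric group is detected on its elementary abelian $2$-subgroups $A$. It therefore suffices to show that $\theta$ annihilates the degree $j$ part of $\kappa(u)$ on the skeleta of $BA$, where $u=[S]-\#S$ for a finite $A$-set $S$.

For a non-trivial character $\chi$ of $A$, put $u_\chi=[A/\ker\chi]-2$. Every transitive $A$-set is a product of sets $A/\ker\chi$. So $u$ is an integral combination of non-constant monomials in the $u_\chi$. By Lemma 4.1, $\kappa(u)$ is a sum of classes $\kappa(u_\chi)$ and $b(u_\chi,u_{\chi'})$. Each of these is pulled back from $B\mathbb Z_2^2$. ∎

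For $R=(r_1,r_2,\dots)$, let $Sq^R$ be the Milnor basis element. The total operation $\lambda=\sum_RSq^R\,\xi_1^{r_1}\xi_2^{r_2}\cdots$ is multiplicative ([Mi]). With $\xi_0=1$, it satisfies
$$\lambda(s)=\sum_{t\ge0}s^{2^t}\xi_t,\qquad\lambda(y)=\sum_{t\ge0}y^{2^t}\xi_t^2,$$
where $s$ is a class of degree one and $y$ is the mod $2$ Chern class of a complex line bundle. The count of binary digits below is the one behind the weight filtration of unstable modules (cf. [Sc]).

**Lemma 4.3.** *Let $m\ge3$, let $j\le2m-2$ be even, and put $r_0=j-\sum_{t\ge1}r_t$. Assume that all $r_t$, $t\ge0$, are even and non-negative, and that $c$ of them are positive. If $2^{c+1}>m^2$, then $Sq^RK_j=0$ in $H^*(G/O)$.*

*Proof.* By Lemma 4.2, it suffices to show that $Sq^R(s_1^as_2^b)=0$ whenever $a+b=j$. Suppose not. Write $a$ and $b$ as sums of distinct powers of $2$, and let $\alpha(a)$ and $\alpha(b)$ be the numbers of terms. Note that $2^{\alpha(a)}\le a+1$.

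Since $\lambda(s^{2^i})=\sum_ts^{2^{i+t}}\xi_t^{2^i}$, these $\alpha(a)+\alpha(b)$ powers can be divided into groups with sums $r_0,r_1,\dots$. If $a$ and $b$ are odd, the two terms equal to $1$ lie in the same group. Then $c\le\alpha(a)+\alpha(b)-1$, and
$$2^{c+1}\le(a+1)(b+1)\le m^2.$$
If $a$ and $b$ are even, then $c\le\alpha(a/2)+\alpha(b/2)$, and
$$2^{c+1}\le2\left(\tfrac a2+1\right)\left(\tfrac b2+1\right)\le\tfrac12(m+1)^2\le m^2.$$
Both cases contradict the hypothesis. ∎

## 5. Proof of Theorem B

The remaining step is the following result.

**Theorem 5.1.** *Let $T^d$ act effectively and with constant defect on a homotopy $\mathbb CP^m$, denoted by $M$. Assume that $m\ge3$ and $m^2<2^{d+2}$. Then there is a homotopy equivalence $f:M\to\mathbb CP^m$ with $\nu(f)^*K_j=0$ for all $j\le2m-2$.*

*Proof of Theorem B from Theorem 5.1.* The action has constant defect and $p(M)=(1+x^2)^{m+1}$. This follows from Theorem C under (B.1), and from Theorem 1.6 under (B.2). In both cases $m^2<2^{d+2}$. Now apply Theorem 5.1 and Corollary 1.3. ∎

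Let $A\cong\mathbb Z_2^d$ and $A'\cong\mathbb Z_8^d$ be the subgroups of $T$ annihilated by $2$ and by $8$.

**Lemma 5.2.** *There is a smooth $(A'\times S^1)$-map $\Sigma\to S(V)$. It induces an $A'$-map $f:M\to P(V)$, which is a homotopy equivalence.*

*Proof.* Put $\Gamma=A'\times S^1$. Since $S^1$ acts freely, every isotropy group $L$ of $\Gamma$ on $\Sigma$ is a finite $2$-group. By (1.4.2), an equivariant cell $\Gamma/L\times D^i$ of $\Sigma$ satisfies $i+1\le\dim\Sigma^L=\dim S(V)^L$. So an equivariant map can be constructed cell by cell, and then smoothed.

The induced map $f$ pulls the Hopf bundle back to $\Sigma$. It is therefore a cohomology isomorphism between simply connected manifolds. ∎

By Lemma 5.2, the equivariant cohomology $H^*_A(M)$ is $H^*(B(A\times S^1))/(e_V)$, and similarly for $A'$. Restriction from $\mathbb Z_8$ to $\mathbb Z_2$ kills the class of degree one and preserves the Chern class. Hence the image of $H^*_{A'}(M)\to H^*_A(M)$ is the subring
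$$\mathcal R=\operatorname{Sym}(\Lambda/2\Lambda)/(e_V).$$
Restriction to a point $x_a\in F_a$ is the map $\mathcal R\to\mathcal R/(w_a)\subset H^*(BA)$.

**Lemma 5.3.** *Assume that the action has constant defect. For each $j$ there is a class $\kappa_j\in\mathcal R$ of degree $j$ with the following properties:*

(5.3.1) *Its restriction to $H^*(M)$ is $f^*\nu(f)^*K_j$.*

(5.3.2) *It is annihilated by every Steenrod operation that annihilates $K_j\in H^*(G/O)$.*

(5.3.3) *Its restriction to each $x_a$ is zero.*

*Proof.* Let $A'$ act coordinatewise on $E_i=(S^{2i+1})^d$. Put $B_i=E_i/A'$ and $M_i=M\times_{A'}E_i$, with projection $\pi:M_i\to B_i$. The map $f$ induces a homotopy equivalence of closed manifolds
$$f_i:M_i\to P(V)\times_{A'}E_i.$$
Put $\nu_i=f_i^*\nu(f_i)\in[M_i,G/O]$.

Since $f_i$ covers the identity of $B_i$, it is transverse to the preimage of any submanifold of $B_i$. So $\nu_i$ restricts to $\nu_{i-1}$ on $M_{i-1}$, and to $f^*\nu(f)$ on a fibre. Up to sign, the stable bundle underlying $\nu_i$ is the Borel construction on $TM-f^*TP(V)$.

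Each $x_a$ defines a section $\sigma_a:B_i\to M_i$. Up to sign, the bundle underlying $\sigma_a^*\nu_i$ is associated with the real virtual representation $T_{x_a}M-T_{f(x_a)}P(V)$ of $A'$. The complexification of this representation is the restriction of $\delta_a$, so it does not depend on $a$. Fix one index $0$ and put
$$\nu_i'=\nu_i-\pi^*\sigma_0^*\nu_i,$$
where the difference is taken with respect to Whitney sum. The classes $(\nu'_i)^*K_j$ are compatible and define an element of $H^j_{A'}(M)$. Let $\kappa_j$ be its restriction to $A$. Then (5.3.1) and (5.3.2) hold.

The bundle underlying $\sigma_a^*\nu_i'$ is trivial, so $\sigma_a^*\nu'_i$ lifts to $[B_i,SG]=1+I(B_i)$. These groups are finite, so the lifts can be chosen compatibly in $i$. By the Segal conjecture, proved by Carlsson ([Ca]), $\varprojlim\pi^0(B_i)$ is the completion of the Burnside ring of $A'$ at its augmentation ideal. Hence on each $B_i$ the lift is $1+u$, where $u$ is an integral combination of classes $[A'/H]-\#(A'/H)$.

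If $A\subset H$, such a class restricts to zero on $A$. Otherwise there is a $g\in A'$ with $g^4\in A$ and $g^4\notin H$. Then $g^2\notin AH$, so $4$ divides $\#(A'/AH)$. As an $A$-set, $A'/H$ consists of $\#(A'/AH)$ isomorphic orbits. Thus the restriction of $u$ to $A$ is $4$ times an element of the augmentation ideal, and (5.3.3) follows from (4.1.2). ∎

*Proof of Theorem 5.1.* By (5.3.1), it suffices to show that $\kappa_j=0$ for even $j\le2m-2$. Suppose not. Represent $\kappa_j$ by a non-zero homogeneous polynomial $P\in\operatorname{Sym}(\Lambda/2\Lambda)$ of degree $j/2\le m-1$. By (5.3.3), $P$ is divisible by every $w_a$.

Since $e_V$ has degree $m+1$, it does not divide $P$. So some linear factor $y_0$ of $e_V$ mod $2$ has a multiplicity $c_0$ in $P$ that is smaller than its multiplicity in $e_V$. By (1.4.3), we can extend $y_0$ to a basis $y_0,\dots,y_d$ of $\Lambda/2\Lambda$ consisting of reductions of the $w_a$. Then $P$ contains a monomial
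$$y_0^{c_0}y_1^{c_1}\cdots y_d^{c_d},\qquad c_i\ge1\ \text{ for all } i.$$

Choose $h$ with $2^h>j$. Define $R$ by $r_{ih}=2c_i$ for $1\le i\le d$, and $r_t=0$ for all other $t\ge1$. Then $r_0=2c_0$, so exactly $d+1$ of the $r_t$, $t\ge0$, are positive. As $2^{d+2}>m^2$, Lemma 4.3 and (5.3.2) show that $e_V$ divides $Sq^RP$.

We now compute $Sq^RP$ by expanding $\lambda(P)$. Only $\xi_0,\xi_h,\dots,\xi_{dh}$ contribute. The terms are indexed by matrices $(c_{il})$ of non-negative integers whose row sums are the exponents of a monomial of $P$. Up to multinomial coefficients, such a term is
$$\prod_{i,l}\left(y_i^{2^{lh}}\xi_{lh}^2\right)^{c_{il}}.$$
Since $c_{il}<2^h$, the exponents of the $y_i$ determine the matrix. So there is no cancellation between different matrices.

The diagonal matrix with entries $c_0,\dots,c_d$ has coefficient one. Hence $Sq^RP$ contains the monomial
$$y_0^{c_0}\prod_{i\ge1}y_i^{c_i2^{ih}}.$$
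It follows that $y_0^{c_0+1}$ does not divide $Sq^RP$. But $y_0^{c_0+1}$ divides $e_V$, a contradiction. ∎

## 6. Proof of Theorem A and Corollary D

*Proof of Theorem A.* For $n=8$ and $n=9$, apply (1.7.2). For $n\ge10$, by (1.7.1) we may assume that $M$ is homotopy equivalent to $\mathbb CP^m$, where $n=2m$. The symmetry rank $d$ satisfies $m\le2d-2$. Hence $m<4d-1$ and
$$m^2\le4(d-1)^2<2^{d+2}.$$
Thus (B.2) holds, and $M$ is homeomorphic to $\mathbb CP^m$. ∎

*Proof of Corollary D.* By (1.7.3), $M$ is a homotopy $S^{10}$ or a homotopy $\mathbb CP^5$. In the first case it is homeomorphic to $S^{10}$ by Smale's theorem. In the second case, (B.2) holds with $m=5$ and $d=3$, since $5<11$ and $25<32$. ∎
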